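\documentclass[a4paper]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{On strong accessibility of finitely generated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract} We prove that acylindricity can replace finite presentability in strong accessibility. In particular every finitely generated torsion-free CSA group has a finite hierarchy over abelian subgroups whose terminal groups are abelian or have no abelian splitting.
\end{abstract}

\section*{Introduction}

By Grushko's theorem a finitely generated group is a free product of finitely many freely indecomposable groups. One would like to have such a prime decomposition also for splittings over cyclic or abelian subgroups. Here a vertex group can split in a way that does not extend to the whole group, and so there are two different questions:

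\begin{enumerate}
\item Is there a bound on the number of edges of a single reduced splitting?
\item Can the group be cut into indecomposable pieces in finitely many rounds, where each round splits the vertex groups of the previous one?
\end{enumerate}

\noindent 1) This is accessibility. For finitely presented groups it was proved by M.~Dunwoody \cite{Du1} for finite edge groups and by M.~Bestvina and M.~Feighn \cite{BF1} for small edge groups. It fails for finitely generated groups \cite{BF2}, \cite{Du2}, but it is restored by a bound on the order of the edge groups (P.~Linnell \cite{Li}) or by acylindricity (Z.~Sela \cite{S1}). R.~Weidmann \cite{W} gave a common generalization of these two theorems, which was extended further by M.~Hill \cite{H1}.

\medskip\noindent 2) This is strong accessibility. For finitely presented groups it was studied by T.~Delzant and L.~Potyagailo \cite{DP}. L.~Louder and N.~Touikan \cite{LT} found a gap in their argument and proved the result under an ascending chain condition and in the absence of dihedral actions, see also \cite{H2}. These theorems need finite presentability, at least in a relative homological form. For groups that are only known to be finitely generated the one case we are aware of is that of limit groups \cite{KM}, \cite{S2}. There the proof uses homomorphisms to free groups, and the groups turn out to be finitely presented.

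\medskip In this paper we answer the second question for torsion-free finitely generated groups in the acylindrical setting.

\medskip Let $G$ be torsion-free. An {\em elementary family} of $G$ is a conjugation invariant set $\M$ of non-trivial subgroups such that every non-trivial element of $G$ lies in exactly one member of $\M$, every member is its own normalizer, and no member contains a non-abelian free group. A subgroup is {\em elementary} if it lies in a member of $\M$. This is the setting of \cite{DP}, with the added requirement that cyclic subgroups are elementary. The main examples are:

\begin{itemize}
\item Torsion-free CSA groups, i.e. groups whose maximal abelian subgroups are malnormal. These include all subgroups of torsion-free hyperbolic groups and all limit groups over such groups.
\item Subgroups of torsion-free groups that are hyperbolic relative to groups without non-abelian free subgroups.
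\item Torsion-free discrete groups of isometries of rank one symmetric spaces of non-compact type.
\end{itemize}

A splitting, or a tree with an action without inversions, is {\em elementary} if its edge groups are elementary. A subgroup is {\em unsplittable} if it fixes a vertex of every elementary tree on which it acts. A {\em finite hierarchy} of $G$ is a finite rooted tree of groups with root $G$ in which the children of a non-terminal group are the vertex groups of a finite elementary graph of groups decomposition of that group.

\begin{Theorem}\label{main} Let $G$ be a finitely generated torsion-free group with an elementary family. Then $G$ has a finite hierarchy whose terminal groups are elementary or unsplittable.
\end{Theorem}

The edge groups are not assumed to be finitely generated. The theorem is new already for finitely generated subgroups of torsion-free hyperbolic groups, which need not be finitely presented \cite{R}.

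\begin{Corollary}\label{cor} Let $G$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item Every non-elementary unsplittable subgroup of $G$ lies in a unique maximal one, and the maximal ones fall into finitely many conjugacy classes.
\item There is a number $h$ with the following property. Let $G=G_0>\ldots>G_l$ be non-elementary groups such that each $G_{j+1}$ is a vertex group of a non-trivial elementary splitting of $G_j$. Then there are at most $h$ indices $j$ for which $G_{j+1}$ is elliptic in all elementary splittings of $G_j$.
\item If all elementary subgroups are finitely presented and $G$ is not, then $G$ has a finitely generated unsplittable subgroup that is not finitely presented.
\end{enumerate}
\end{Corollary}

The second statement says that JSJ hierarchies are finite. For instance, suppose that $G$ is CSA and that its abelian subgroups are finitely generated. Then one can alternate Grushko decompositions and abelian JSJ decompositions, and the non-abelian vertex groups of the latter are universally elliptic or surface groups \cite{GL}. So this process stops. The third statement shows that a torsion-free hyperbolic group is coherent as soon as its finitely generated subgroups without free or cyclic splittings are finitely presented.

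We do not treat groups with torsion, and our argument gives no bound on the height of the hierarchy.

\medskip The known proofs for finitely presented groups follow a simply connected complex down a given hierarchy. In our case no cofinite complex need carry all relations, and new relations could become necessary at every level. We rule this out as follows. We choose a smallest set of data from which $G$ can be recovered by repeatedly adjoining elementary subgroups and subgroups that are elliptic throughout the hierarchy. An $\ell^2$-dimension count shows that these data are independent. We then show that independence forces each step of the recovery to be a graph of groups, with no further relation.

\medskip Several ingredients come from earlier work. The resolution with vertices at infinity is that of Delzant and Potyagailo, and Lemma~\ref{stable} is a version of the argument with stable pairs and cones of Louder and Touikan. Lemma~\ref{normal} is the tree of cylinders of V.~Guirardel and G.~Levitt \cite{GL}. The von Neumann trace was brought to accessibility by Linnell. Our use of cocycles with values in affiliated operators follows J.~Peterson and A.~Thom \cite{PT}, and our notion of independence is modelled on the $L^2$-independence of Y.~Antol\'{\i}n and A.~Jaikin-Zapirain \cite{AJ}. The idea that adjoining roots without loss of complexity creates no unexpected relations appears, for free products, in work of Louder \cite{Lo}.

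\medskip Sections~\ref{hierarchies}, \ref{cocycles} and \ref{tracks} set up hierarchies, cocycles and tracks. Theorem~\ref{main} and its corollary are proved in Section~\ref{proof}.

\section{Hierarchies}\label{hierarchies}

From now on $G$ and $\M$ are as in Theorem~\ref{main} and $G$ is not elementary. We write $g\cdot M$ for $gMg^{-1}$. A non-trivial element $g$ fixes exactly one member of $\M$, namely the member $M_g$ that contains it. As $G$ is torsion-free, a set of two or three members has trivial stabilizer. For $K\le G$ we put $$\M(K)=\{M\in\M\,|\,M\cap K\neq 1\}.$$

A point of a $G$-set is {\em free} if its stabilizer is trivial. If the stabilizer is non-trivial and elementary then the member of $\M$ that contains it is the {\em label} of the point. {\em Cofinite} means having finitely many orbits.

A group that acts on a tree with trivial edge stabilizers is a free product of vertex stabilizers and a free group. If it is elementary then it is therefore cyclic or fixes a vertex. Note also that a non-elementary group fixes at most one vertex of an elementary tree.

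\begin{Lemma}\label{normal} Let $L\le G$ act on an elementary tree $T_0$. There is an elementary $L$-tree $T$ whose vertices are those of $T_0$, called {\em main}, together with a non-empty set of {\em auxiliary} vertices, such that the following hold:
\begin{enumerate}
\item Every edge joins a main vertex to an auxiliary vertex, and auxiliary vertices have elementary stabilizers.
\item For $M\in\M(L)$ the group $M\cap L$ is either generated by a hyperbolic element or is the stabilizer of an auxiliary vertex $\phi(M)$. In the second case $\phi(M)$ is the only auxiliary vertex with label $M$.
\end{enumerate}
\end{Lemma}

\noindent{\em Proof } Let $T_M\subset T_0$ be the union of the fixed sets of the non-trivial elements of $M\cap L$. If $T_M$ is empty then $M\cap L$ is free, hence cyclic. Otherwise $T_M$ is a subtree. Indeed, suppose that an edge between fixed vertices of non-trivial elements $a,b\in M\cap L$ had trivial stabilizer in $M\cap L$. After collapsing all edges outside its $(M\cap L)$-orbit we see that $a$ and $b$ generate a free group of rank two, which is impossible.

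Every edge with non-trivial stabilizer lies in exactly one $T_M$. Replace each non-empty $T_M$ by the cone over its vertex set, with apex $\phi(M)$, and subdivide the remaining edges. If this creates no auxiliary vertex then $L$ is trivial and $T_0$ is a point, and we attach a leaf.\hfill$\Box$

\medskip We call $T$ the {\em normal form} of $T_0$. An edge with label $M$ is incident to $\phi(M)$. Thus distinct edges at a main vertex never have the same label, a main vertex $w$ is adjacent to $\phi(M)$ for all $M\in\M(L_w)$, and non-trivial elements have bounded fixed sets.

If $M\cap L$ is generated by a hyperbolic element then we let $\phi(M)$ be one of the two ends of its axis, chosen equivariantly. The map $\phi:\M(L)\to T\cup\partial T$ is injective: if hyperbolic elements $g,g'$ have a common end then some $g^ag'^b$ with $a,b\ne 0$ fixes a ray and is therefore trivial.

\medskip It is convenient to describe hierarchies by $G$-sets. A {\em tower} is a sequence of $G$-sets $V_0,V_1,\ldots$, its {\em levels}, together with an equivariant choice of an elementary $G_v$-tree for every $v\in V_n$. We require that $V_0$ is a point and that $V_{n+1}$ is the disjoint union of the vertex sets of the trees at the points of $V_n$. The trees need not be minimal or cofinite, and they may be points. We write $T_v$ for the normal form of the tree at $v$. If the sequence stops with $V_h$ then the tower has {\em height} $h$, and the stabilizers of the points of $V_h$ are its {\em terminal groups}. A non-elementary group fixes at most one point of each level.

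A {\em branch} of an infinite tower is a sequence $\beta=(v_0,v_1,\ldots)$ in which $v_{n+1}$ is a main vertex of $T_{v_n}$. Let $\Omega$ be the set of branches whose stabilizer $G_\beta=\bigcap G_{v_n}$ is non-elementary.

For a $G$-set $S$ let $I(S)$ be the bipartite graph with vertex set $S\sqcup\M$ in which $s$ is joined to $M$ if $M\in\M(G_s)$.

\begin{Lemma}\label{omega} The graph $I(\Omega)$ is a forest.
\end{Lemma}

\noindent{\em Proof } Suppose that $\beta_1,M_1,\ldots,\beta_k,M_k$ is an embedded cycle. Let $v$ be the last point common to all $\beta_j$ and let $w_j\in T_v$ be the next point of $\beta_j$. Then $w_1,\phi(M_1),\ldots,w_k,\phi(M_k)$ is a closed path in $T_v$ that visits each $\phi(M_j)$ once. As $w_j\neq w_{j+1}$ for some $j$, it traverses some edge exactly once. This is impossible in a tree.\hfill$\Box$

\medskip In the next two sections we fix an infinite tower. After inserting a level we can assume that the tree at $V_0$ is a point.

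\section{Cocycles}\label{cocycles}

Let $\tr$ be the trace of the von Neumann algebra of $G$, put $\|x\|_2^2=\tr(x^*x)$, and let $\U\supset\mathbb CG$ be the algebra of affiliated operators. We use the following facts, see \cite[Chapter 8]{Lu} and \cite{PT}.

\begin{itemize}
\item The ring $\U$ is von Neumann regular. Thus kernels, images and cokernels of maps between finitely generated projective right $\U$-modules are finitely generated projective.
\item These modules have a real valued additive dimension with $\dim\U=1$, and only the zero module has dimension $0$.
\item For $g\neq1$ the spectral measure of $g$ is Lebesgue measure on the circle. In particular $1-g$ is invertible in $\U$.
\end{itemize}

A function $f$ from a $G$-set to $\U$ is {\em equivariant} if $f(gx)=gf(x)$. Such a function vanishes at all points that are not free. On a cofinite $G$-set the equivariant functions form a right $\U$-module whose dimension is the number of free orbits.

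An {\em affine action} on $\U$ is an action of the form $u\mapsto gu+d(g)$. In such an action every non-trivial element has exactly one fixed point. An affine action of $G$ is {\em admissible} if every $M\in\M$ and every $G_\beta$ with $\beta\in\Omega$ has a fixed point.

Let $u_0,u_1,\ldots$ be a sequence in $\U$ such that $u_{k+N}=gu_k$ for all $k\ge k_0$, where $g\neq 1$. We define its sum to be
$$\sum_{k<k_0}u_k+(1-g)^{-1}\sum_{k_0\le k<k_0+N}u_k .$$
This value does not change if $k_0$ is increased or if $(N,g)$ is replaced by $(lN,g^l)$. The following lemma says that such sums cannot cancel for hidden reasons.

\begin{Lemma}\label{poles} Let $E$ be a free $G$-set and $\gamma_0,\ldots,\gamma_k\in\mathbb CE$. Let $g_1,\ldots,g_k$ be non-trivial elements with $\langle g_i\rangle\cap\langle g_j\rangle=1$ for $i\neq j$. Suppose that
$$f(\gamma_0)+\sum_{j=1}^k(1-g_j)^{-1}f(\gamma_j)=0$$
for every equivariant $f:E\to\U$. Then there are $\eta_j\in\mathbb CE$ with $\gamma_j=(1-g_j)\eta_j$ for $1\le j\le k$ and $\gamma_0+\sum\eta_j=0$.
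\end{Lemma}

\noindent{\em Proof } Working in one orbit at a time we can assume that $E=G$ and that $\gamma_0+\sum(1-g_j)^{-1}\gamma_j=0$ in $\U$. It suffices to show that $\gamma_1\in(1-g_1)\mathbb CG$. Suppose not. Write $\gamma_1=\sum_a P_a(g_1)a$, where the $P_a$ are Laurent polynomials and the elements $a$ represent distinct cosets $\langle g_1\rangle a$. Then $P_a(1)\neq0$ for some $a$.

Let $0<t,\lambda<1$. Below $c$ and $C$ denote positive constants that do not depend on $t$ and $\lambda$. Let $p$ be the spectral projection of $g_1$ for the arc $\{e^{i\theta}\,|\,t\le\theta\le2t\}$ and put $x=p(1-g_1)^{-1}\gamma_1$. The contributions of distinct cosets to $x$ are orthogonal, so for small $t$ we have
$$\|x\|\le C/t\qquad\hbox{and}\qquad\|x\|_2^2\ge c/t .$$
For $j\ge2$ let $q_j$ be the spectral projection of $g_j$ for the arc $|\theta|<\lambda t$ and put $y_j=(1-q_j)(1-g_j)^{-1}$. This operator is bounded and $\|y_j\|_2^2\le C/(\lambda t)$. As $\langle g_1\rangle\cap\langle g_j\rangle=1$ we get
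$$\|py_j\|_2^2=\tr(p)\tr(y_jy_j^*)\le C/\lambda .$$
Now $x=x_1+x_2$ where
$$x_1=-p\gamma_0-\sum_{j\ge2}py_j\gamma_j\qquad\hbox{and}\qquad x_2=-\sum_{j\ge2}pq_j(1-g_j)^{-1}\gamma_j .$$
The range projection $q$ of $x_2$ has trace at most $\sum\tr(q_j)\le k\lambda t$, and $(1-q)x=(1-q)x_1$. After enlarging $C$ we obtain
$$c/t\le\|qx\|_2^2+\|(1-q)x_1\|_2^2\le C\lambda/t+C/\lambda .$$
This is false if we first choose $\lambda$ with $C\lambda<c/2$ and then let $t$ tend to $0$.\hfill$\Box$

\medskip We consider cofinite $G$-complexes $X$ built from vertices, edges and triangles. The vertices of each cell are distinct, but different cells may have the same vertices. We assume that $G$ acts freely on the unoriented edges and on the triangles, that vertex stabilizers are elementary, and that the two ends of an edge never have the same label. The {\em link} of a vertex $x$ is the graph whose vertices are the edges at $x$ and whose edges are the corners of triangles at $x$.

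Such a complex comes with a possibly empty invariant set of {\em pinned} edges. If $e=[x,y]$ is pinned then we are given, equivariantly, the following data:
\begin{itemize}
\item a branch $\beta\in\Omega$, at which $e$ is said to be pinned;
\item non-trivial elements $a\in G_x\cap G_\beta$ and $b\in G_y\cap G_\beta$;
\item two triangles, the {\em flaps} of $e$, one whose sides at $x$ lie on $e$ and $ae$, and one whose sides at $y$ lie on $e$ and $be$.
\end{itemize}

We call $X$ a {\em complex of level $n$} if in addition its set of components is mapped equivariantly to $V_n$, every edge pinned at $\beta=(v_0,v_1,\ldots)$ lies over $v_n$, and, in the case $n\ge1$, all links are non-empty and connected.

A {\em cocycle} on $X$ is an equivariant antisymmetric function on the oriented edges that vanishes on the boundaries of triangles and on the pinned edges. Let $Z^1(X)$ be the module of cocycles, let $B^1(X)\subset Z^1(X)$ consist of the coboundaries $\delta f$ of equivariant functions on the vertices, and put
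$$b(X)=\dim Z^1(X)/B^1(X).$$
A cocycle is {\em global} if it equals $\delta f$ for a function $f$ on the vertices that is equivariant for some admissible affine action. We call $X$ {\em independent} if all of its cocycles are global.

A finite $1$-chain $z$ is {\em balanced} if $\partial z$ is supported on labelled vertices and, for every $M\in\M$, its coefficients at the vertices with label $M$ add up to zero. Global cocycles vanish on balanced chains, since $f$ sends every vertex with label $M$ to the unique fixed point of $M$.

\section{Tracks}\label{tracks}

Let $X$ be a complex of level $n$. We construct from it a complex $X'$ of level $n+1$.

If a vertex $x$ over $v\in V_n$ has label $M$ then we put $\phi(x)=\phi(M)\in T_v\cup\partial T_v$. The free vertices over $v$ are sent to auxiliary vertices of $T_v$ in any equivariant way. We call $x$ {\em ideal} if $\phi(x)$ is an end. There are no ideal vertices at level $0$, so ideal vertices have connected links. Adjacent vertices are never sent to the same end. Thus an edge $e$ determines a geodesic $\phi(e)$, possibly degenerate or infinite. A triangle determines a tripod, which has a vertex of $T_v$ as its {\em centre} and one {\em leg} for each vertex of the triangle.

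A {\em crossing} is a pair $(e,\varepsilon)$ where $\varepsilon$ is an edge of $\phi(e)$. A {\em passage} is a pair $(e,w)$ where $w$ is a main vertex of $\phi(e)$. Every passage lies between two crossings, and every crossing is adjacent to exactly one passage. Let $e_1,e_2$ be the edges of a triangle at its vertex $x$. The crossings $(e_1,\varepsilon)$ and $(e_2,\varepsilon)$ are {\em parallel} if $\varepsilon$ lies on the leg of $x$. The passages $(e_1,w)$ and $(e_2,w)$ are {\em parallel} if $w$ lies on this leg and is not the centre. We consider the equivalence relations generated by parallelism. The classes of crossings are called {\em tracks}. The complex $X'$ is defined as follows:

\begin{enumerate}
\item The vertices are the tracks.
\item The edges are the classes of passages. The class of a passage joins the tracks of the two adjacent crossings.
\item The triangles are the triangles of $X$ whose centre is a main vertex $w$. They are attached along their three passages through $w$.
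\item The pinned edges are the classes of passages of pinned edges of $X$.
\end{enumerate}

Each cell of $X'$ lies over a main vertex, i.e. over a point of $V_{n+1}$, and it also comes from a well-defined component of $X$.

\medskip Let $x$ be an ideal vertex. Its link is connected, so any two edges at $x$ have equivalent crossings and passages sufficiently close to $\phi(x)$. Apply this to $e$ and $ge$, where $e$ is an edge at $x$ and $g\in G_x$ translates towards $\phi(x)$. We find that the sequence of tracks and edges of $X'$ that $e$ meets on its way to $\phi(x)$ is {\em eventually periodic}: from some point on, moving along by the translation length of $g$ amounts to applying $g$.

\begin{Lemma}\label{derived} $X'$ is a complex of level $n+1$.
\end{Lemma}

\noindent{\em Proof } Periodicity shows that $X'$ is cofinite. The stabilizer of a track fixes an edge of some $T_v$ and is elementary. The two ends of an edge of $X'$ lie over distinct edges of $T_v$ at a main vertex. So they do not have the same label, and $G$ acts freely on the edges of $X'$. Parallel crossings are adjacent either to parallel passages or to two sides of a corner of $X'$, so links are connected.

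Let $e=[x,y]$ be pinned at $\beta$ and let $w$ be the point of $\beta$ in $V_{n+1}$. All vertices of the flaps have labels in $\M(G_w)$ and are therefore sent to neighbours of $w$. Hence $e$ has a single passage and both flaps have centre $w$. The flaps show that the two tracks met by $e$ are fixed by $a$ and $b$ respectively. Thus the class of this passage is pinned at $\beta$, with the same flaps.\hfill$\Box$

\medskip Along an edge of $X$ we list its initial vertex, the tracks it meets and its terminal vertex, omitting ideal vertices. Call two consecutive terms related if there is no passage between them. The classes of the resulting equivalence relation on tracks and non-ideal vertices are the {\em junctions}. A junction lies over an auxiliary vertex and so has elementary stabilizer.

Let $D$ be the graph whose vertices are the junctions and the components of $X'$, with one edge for each track, joining the junction and the component that contain this track. The graph $D$ is cofinite. Every edge of $X$ traces a path in $D$, and two edges at an ideal vertex meet a common track. So the components of $D$ correspond to those of $X$.

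For any cofinite $G$-graph $D$ we write $\kappa(D)$ for the number of orbits of free edges minus the number of orbits of free vertices.

\medskip For $c'\in Z^1(X')$ and an oriented edge $e$ of $X$ let $r(c')(e)$ be the sum of the values of $c'$ on the passages of $e$. Infinite sums are eventually periodic and are evaluated as in Section~\ref{cocycles}. Around a triangle the contributions of each leg cancel. What remains is either nothing or the value of $c'$ on the boundary of a triangle of $X'$. As $r(c')$ also vanishes on pinned edges, we obtain a linear map $r:Z^1(X')\to Z^1(X)$.

\begin{Lemma}\label{step} If $X$ is independent then so is $X'$. In any case $$b(X)\ge b(X')+\kappa(D).$$
\end{Lemma}

\noindent{\em Proof } Suppose that $r(c')=\delta f$, where $f$ is equivariant for some affine action. Given a crossing $(e,\varepsilon)$ and an end $x$ of $e$, add to $f(x)$ the values of $c'$ on the passages of $e$ from $x$ up to $\varepsilon$. Both ends of $e$ give the same result since $r(c')=\delta f$. Parallel crossings give the same result, as one sees by starting from their common vertex. We thus obtain a function $f'$ on the tracks which is equivariant for the same affine action and satisfies $c'=\delta f'$. This proves the first claim.

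By construction $f$ and $f'$ together are constant on junctions. Taking the linear action we see that the kernel of $Z^1(X')\to Z^1(X)/B^1(X)$ consists of coboundaries of equivariant functions on the junctions. Let $j$, $t$ and $k$ be the numbers of orbits of free junctions, free tracks and free components of $X'$. Then $\dim B^1(X')=t-k$, and so
$$b(X)\ge\dim Z^1(X')-j=b(X')+t-k-j=b(X')+\kappa(D).\eqno\Box$$

\medskip Now let $X_0$ be a complex of level $0$ and put $X_{n+1}=X_n'$. The number of orbits of triangles cannot increase, so for large $n$ all $X_n$ have the same triangles. Each of these triangles lies over a point of every level and thus determines a branch.

Call two sides of such triangles {\em stably glued} if they lie on the same edge of $X_n$ for all large $n$. This is an equivalence relation, and we write $[\xi]$ for the class of a side $\xi$. Edges are free, so a class contains at most one side from each orbit. Hence there are only finitely many orbits of stably glued pairs. We fix $m\ge1$ such that for all $n\ge m$ the triangles of $X_n$ are the same and stably glued sides lie on the same edge of $X_n$. We call $m$ a {\em stable level}.

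Having stably glued sides generates an equivalence relation on the triangles of $X_m$. Its classes are called {\em clusters}. All triangles of a cluster $Y$ determine the same branch $\beta(Y)$, and so $G_Y\le G_{\beta(Y)}$.

\begin{Lemma}\label{stable} In an embedded cycle of a link of $X_m$ any two consecutive corners meet along stably glued sides.
\end{Lemma}

\noindent{\em Proof } Let the cycle consist of distinct edges $e_j$, $j\in\mathbb Z/k$, and corners $\sigma_j$ whose sides $\xi_j^-$ and $\xi_j^+$ lie on $e_{j-1}$ and $e_j$. We construct non-empty sets $\mathbb Z/k=J_m\supset J_{m+1}\supset\ldots$ such that the corners $\sigma_j$ with $j\in J_n$, in their cyclic order, form a closed path in a link of $X_n$.

Suppose that $J_n$ is given and let $x$ be the common vertex of its corners. The centres of the corresponding triangles are main vertices. Choose one of them, $w$, such that no other lies between $\phi(x)$ and $w$. If one side of $\sigma_j$ passes through $w$ then $w$ lies on the leg of $x$, so the other side passes through $w$ as well. Going around the path we see that all of its edges pass through $w$, and that they meet the same track just before $w$. If $\sigma_j$ does not have centre $w$ then its two passages through $w$ are parallel. So we can take for $J_{n+1}$ the set of those $j\in J_n$ for which $\sigma_j$ has centre $w$.

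The sets $J_n$ are eventually equal to some $J$. If $j'$ is the successor of $j$ in $J$ then $\xi_j^+$ and $\xi_{j'}^-$ are stably glued. By the choice of $m$ this gives $e_j=e_{j'-1}$, and so $j'=j+1$. Hence $J=\mathbb Z/k$.\hfill$\Box$

\medskip We need three graphs associated with $X_m$.

\begin{itemize}
\item The vertices of $X^*$ are the edges and the triangles of $X_m$. Its edges are the sides, directed from the edge to the triangle. Paths in links of $X_m$ are regarded as paths in $X^*$.
\item The graph $B$ is obtained from $X^*$ by identifying stably glued sides. Its vertices are the edges of $X_m$ and the clusters. It is cofinite, its edges are free, and its components correspond to those of $X_m$.
\item For a cluster $Y$ the vertices of $Y^*$ are the triangles of $Y$ and the classes $[\xi]$ of their sides. Each side $\xi$ is an edge from $[\xi]$ to its triangle. This graph is connected and $G_Y$ acts freely on it.
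\end{itemize}

An equivariant function $\alpha$ on the sides is {\em flat} if on each $Y^*$ it is the coboundary of a function $f_Y$ with the following two properties. First, $f_Y$ is equivariant for an affine action of $G_Y$ in which every elementary subgroup has a fixed point. Second, if $Y$ contains a flap then $f_Y$ vanishes on the triangles. Every equivariant function on the edges of $B$ is flat: take $f_Y=0$ on the triangles and $f_Y([\xi])=-\alpha(\xi)$.

\begin{Lemma}\label{flat} Let $\alpha$ be flat. There is an equivariant function $u(e,x)$, defined for the edges $e$ of $X_m$ and their ends $x$, such that
$$u(e_2,x)-u(e_1,x)=\alpha(\gamma)$$
for every path $\gamma$ from $e_1$ to $e_2$ in the link of $x$. The formula
$$c_\alpha(e)=u(e,x)-u(e,y),\qquad e=[x,y],$$
defines a cocycle. If $c_\alpha=\delta f$ with $f$ equivariant for an affine action, then $\alpha$ is the coboundary of a function on $X^*$ that is equivariant for the same action.
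\end{Lemma}

\noindent{\em Proof } By Lemma~\ref{stable} an embedded cycle of a link gives a closed path in some $Y^*$, so $\alpha$ vanishes on it. Thus $u(\,\cdot\,,x)$ exists and is unique up to a constant. We have to make it $G_x$-equivariant. The group $G_x$ acts affinely on the set of choices, so this is possible if $G_x$ is cyclic.

Suppose that $G_x$ is not cyclic. In the subdivided link of $x$ identify stably glued sides, together with the corners to which they lead. By Lemma~\ref{stable} the result is a tree. Its edges are free, so $G_x$ fixes a vertex. This means that $G_x$ preserves a set of corners at $x$ that is connected through stably glued sides. These corners lie in one cluster $Y$, and $G_x\le G_Y$. Let $u_0$ be the fixed point of $G_x$ in the affine action of $G_Y$. For a side $\xi$ of one of these corners, lying on the edge $e$, put $u(e,x)=f_Y([\xi])-u_0$. This extends to an equivariant choice on the whole link.

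The sum of $c_\alpha$ around a triangle is the value of $\alpha$ on the three corners, which is zero. Let $e=[x,y]$ be pinned. The sides of the flaps and of their translates under $a^{-1}$ and $b^{-1}$ that lie on $e$ stay on a common edge at all later levels. So they are stably glued, and $\alpha$ takes the same value $\alpha_0$ on all of them. The flap at $x$ gives $(a-1)u(e,x)=(1-a)\alpha_0$, whence $u(e,x)=-\alpha_0$. In the same way $u(e,y)=-\alpha_0$. Thus $c_\alpha(e)=0$ and $c_\alpha$ is a cocycle.

If $c_\alpha=\delta f$ then $F(e)=f(x)+u(e,x)$ does not depend on the end $x$ of $e$. For a side $\xi$ of a triangle $\sigma$ that lies on $e$, the value $F(\sigma)=F(e)+\alpha(\xi)$ does not depend on $\xi$. We have $\alpha=\delta F$.\hfill$\Box$

\medskip At labelled vertices $u$ is unique. At free vertices we normalize it to vanish on an equivariantly chosen edge. Then $c_\alpha$ depends linearly on $\alpha$. If $\alpha$ is a function on the edges of $B$ and $\alpha=\delta F$, then $F$ is constant on the triangles of each cluster. So $c_\alpha$ lies in $B^1(X_m)$ only if $\alpha$ is the coboundary of an equivariant function on the vertices of $B$. This shows that
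\begin{equation}\label{bottom} b(X_m)\ge\kappa(B).\end{equation}

\section{Proof of the theorem}\label{proof}

We begin by reducing the theorem to a statement about a single tower.

\begin{Lemma}\label{reduction} Suppose that for every infinite tower there is a tower of finite height whose terminal groups are elementary or of the form $G_\beta$ with $\beta\in\Omega$. Then there is a tower of finite height whose terminal groups are elementary or unsplittable, and Theorem~\ref{main} holds.
\end{Lemma}

\noindent{\em Proof } A tower of height $h$ can be continued by any other tower $(V_j')$: put $V_{h+j}=V_h\times V_j'$ and use at $(v,v')$ the tree at $v'$. Now $G$ has only countably many finitely generated subgroups. By concatenating we therefore obtain an infinite tower with the following property: a finitely generated subgroup that fixes one of its branches fixes a point in every level of every tower.

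Apply the hypothesis to this tower. We get a tower of finite height. Let $A=G_\beta$ be a non-elementary terminal group of it, the stabilizer of the point $v$, and let $A$ act on an elementary tree $T$. Add a level, using translates of $T$ on the orbit of $v$ and points elsewhere. Every non-elementary finitely generated subgroup of $A$ fixes a point of the new level. It fixes no point of the previous level other than $v$, so it fixes a unique vertex of $T$. Any two such subgroups lie in a third, so $A$ fixes this vertex. Thus $A$ is unsplittable.

It remains to extract a finite hierarchy. Suppose that $G_v$ is non-elementary and generated by finitely many elementary subgroups, as $G$ is. Each of these subgroups is cyclic or fixes an auxiliary vertex of $T_v$. By standard Bass--Serre theory $T_v$ has a cofinite invariant subtree, and each main vertex group of this subtree is generated by finitely many elements together with finitely many edge groups. So these vertex groups are again generated by finitely many elementary subgroups. Vertices outside the subtree have elementary stabilizers. We continue with the non-elementary vertex groups and obtain a finite hierarchy.\hfill$\Box$

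\medskip We now fix an infinite tower as in Sections~\ref{cocycles} and \ref{tracks}, and verify the hypothesis of Lemma~\ref{reduction}.

A {\em graph on $\M$} is a $G$-invariant simplicial graph $\Gamma$ with vertex set $\M$ that has a finite number $|\Gamma|$ of orbits of edges. Let $\sim_\Gamma$ be the smallest invariant equivalence relation on $\M$ such that the following hold:

\begin{enumerate}
\item[(a)] Adjacent vertices of $\Gamma$ are equivalent.
\item[(b)] For each $\beta\in\Omega$ all members of $\M(G_\beta)$ are equivalent.
\item[(c)] If $g\neq1$ and $N\sim_\Gamma g\cdot N$ then $N\sim_\Gamma M_g$.
\end{enumerate}

We say that $\Gamma$ {\em spans} a subgroup $K$ if $\M(K)$ lies in a single class. By (c) this is the case if $K$ preserves a class. Elementary subgroups and subgroups that fix a branch are spanned by every graph.

\begin{Lemma}\label{span} Let $C$ be a component of a complex $X_0$ of level $0$. Then $G_C$ is spanned by a graph $\Gamma$ on $\M$ with $|\Gamma|\le b(X_0)$.
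\end{Lemma}

\noindent{\em Proof } We first make an observation. Let $D$ be a cofinite $G$-graph without inversions whose components have non-trivial stabilizers, and suppose that $\Gamma$ spans all vertex stabilizers of $D$. Then we can span the stabilizers of all components by adding at most $\kappa(D)$ orbits of edges to $\Gamma$.

To see this we assign equivariantly a class of $\sim_\Gamma$ to each vertex of $D$. Call an edge good if its ends have the same class. A vertex $p$ that is not free receives the class containing $\M(G_p)$. This makes all edges good that are not free. Now consider a component of $G\backslash D$.

If it contains a vertex that is not free, choose a spanning forest in which each tree has exactly one such vertex, and propagate the classes along the forest. If all of its vertices are free, lift a maximal tree to $D$. Some edge joins this lift to its translate by an element $g\neq1$, and we give all vertices of the lift the class of $M_g$. In both cases we have at least as many orbits of good free edges as there are orbits of free vertices. For each remaining orbit of edges we add to $\Gamma$ one orbit of edges that merges the two classes. Then each component of $D$ carries a single class, which is preserved by its stabilizer. This proves the observation.

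Let $m$ be a stable level for $X_0$. We show by downward induction on $n\le m$ that the stabilizer of a component $C$ of $X_n$ is spanned by a graph with at most $b(GC)$ orbits of edges. All our constructions can be carried out for each orbit $GC$ of components separately, and $b$ is additive. We can assume that $G_C\neq 1$. For $n=m$ apply the observation to $B$ and the graph without edges, and use (\ref{bottom}). For $n<m$ the induction hypothesis gives a graph with at most $b((GC)')$ orbits of edges that spans the stabilizers of all components of $(GC)'$. Apply the observation to the graph $D$ of $GC$ and use Lemma~\ref{step}.\hfill$\Box$

\medskip Let $g_1,\ldots,g_k$ generate $G$ and let $N\in\M$. The orbits of the pairs $\{N,g_j\cdot N\}$ with $g_j\notin N$ form a graph that spans $G$. {\em From now on $\Gamma$ is a graph that spans $G$ and for which $|\Gamma|$ is minimal.} Writing $\pi_0$ for the set of components, we define $G$-sets
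$$S_0=\pi_0(\Gamma)\sqcup\Omega,\qquad S_{i+1}=\pi_0(I(S_i)).$$
All of their points have non-trivial stabilizers. There are natural maps $S_i\to S_{i+1}$. When $i$ is understood we write $s(\beta)$ for the image of $\beta\in\Omega$ in $S_i$.

Each $M\in\M$ is adjacent in $I(S_{i+1})$ to the component of $I(S_i)$ that contains it. So the relation on $\M$ of lying in the same component of $I(S_i)$ grows with $i$. The union of these relations satisfies (a), (b) and (c), and therefore has a single class. Hence for large $i$ the members $N,g_1\cdot N,\ldots,g_k\cdot N$ lie in one component of $I(S_i)$. This component is a point of $S_{i+1}$ that is fixed by $G$, and so $I(S_{i+1})$ is connected. We fix $q$ such that $S_q$ is a point.

Our aim is to show that $\Gamma$ and all $I(S_i)$ are forests.

\medskip Let $\Delta_i$ be the disjoint union, over $s\in S_i$, of the $2$-skeleta of the simplices with vertex sets $\{s\}\times\M(G_s)$. The vertex $(s,M)$ has label $M$, and every cofinite invariant subcomplex of $\Delta_i$ is a complex of level $0$. There are natural label preserving maps $\Delta_i\to\Delta_{i+1}$, and we regard the edges of $\Gamma$ as edges of each $\Delta_i$.

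A cofinite invariant subcomplex $X\subset\Delta_i$ with a set of pinned edges is {\em controlled} if the following hold:

\begin{enumerate}
\item $X$ contains the edges of $\Gamma$.
\item Every edge pinned at $\beta$ lies over $s(\beta)$.
\item The only cocycle on $X$ that vanishes on $\Gamma$ is zero.
\end{enumerate}

The edges of $\Gamma$ and their ends form a controlled complex. The union of two controlled complexes is controlled, and so is the image of a controlled complex in $\Delta_{i+1}$.

\begin{Lemma}\label{control} Every cofinite invariant subcomplex of $\Delta_i$ lies in a controlled complex. For $\beta\in\Omega$ and distinct $M,N\in\M(G_\beta)$ there is a controlled complex in which the edge $\{M,N\}$ over $s(\beta)$ is pinned.
\end{Lemma}

\noindent{\em Proof } For the second claim add the orbits of this edge and of two flaps to any controlled complex, and pin the edge. A cocycle vanishes on the pinned edge and its translates, hence also on the third sides of the flaps.

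For the first claim it suffices to deal with a single edge. Call $M,N\in\M(G_s)$ {\em linked over $s$} if they are equal or if the edge $\{M,N\}$ over $s$ lies in a controlled complex. This relation is transitive, because we can add a triangle together with its third side.

Next let $1\neq g\in G_s$ and suppose that $N\neq M_g$ is linked to $g\cdot N$. Add the orbit of the triangle $\{M_g,N,g\cdot N\}$ with its sides. Every cocycle $c$ then satisfies
$$(g-1)\,c(M_g,N)=c(N,g\cdot N).$$
As $g-1$ is invertible the complex is still controlled, so $M_g$ is linked to $N$. It follows that if a non-empty $G_s$-invariant subset of $\M(G_s)$ is pairwise linked then so is all of $\M(G_s)$.

We conclude by induction on $i$. For $s\in\Omega$ use the second claim. For $s\in\pi_0(\Gamma)$ the vertices of $s$ are linked by transitivity. For $s\in S_{i+1}$ the members of $\M$ that are vertices of the component $s$ of $I(S_i)$ are linked by the induction hypothesis and transitivity.\hfill$\Box$

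\medskip The minimality of $\Gamma$ is used only in the following lemma.

\begin{Lemma}\label{independent} The graph $\Gamma$ is a forest, and every controlled complex is independent.
\end{Lemma}

\noindent{\em Proof } The vertex set of $\Delta_q$ is $\M$. Let $X\subset\Delta_q$ be controlled and contain the edges $\{N,g_j\cdot N\}$ from above, so that it has a $G$-invariant component. By Lemma~\ref{span} and the minimality of $\Gamma$ we have $\dim Z^1(X)\ge b(X)\ge|\Gamma|$. Restriction to $\Gamma$ is an injective map $Z^1(X)\to\U^{|\Gamma|}$. Its cokernel has dimension $0$, so it is bijective.

Thus an equivariant function on the oriented edges of $\Gamma$ extends uniquely to a cocycle on each such $X$. By Lemma~\ref{control} these extensions fit together to an equivariant function $c$ on all pairs in $\M$ which vanishes on the boundaries of triangles and on the pairs in each $\M(G_\beta)$. Put
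$$f(M)=c(N,M)\qquad\hbox{and}\qquad d(g)=c(N,g\cdot N).$$
Then $c=\delta f$ and $f(g\cdot M)=gf(M)+d(g)$. The affine action given by $d$ is admissible, since $M$ fixes $f(M)$ and $G_\beta$ fixes $f(M)$ for $M\in\M(G_\beta)$.

Now let $c_0$ be a cocycle on a controlled complex in any $\Delta_i$. We have just shown that it agrees on $\Gamma$ with a global cocycle. The two are equal as the complex is controlled.

Finally, an embedded cycle of $\Gamma$ would be a non-zero element of the free $\mathbb CG$-module on the edges of $\Gamma$. Some equivariant function would not vanish on it. This is impossible since every such function has the form $\delta f$.\hfill$\Box$

\medskip Let $X_0\subset\Delta_i$ be controlled. By Lemmas~\ref{independent} and \ref{step} all $X_n$ are independent. Each component of $X_n$ comes from a component of $X_0$ and so lies over a point of $S_i$. Edges pinned at $\beta$ and their flaps still lie over $s(\beta)$.

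\begin{Lemma}\label{cluster} Suppose that $I(S_j)$ is a forest for all $j<i$. Let $X_0\subset\Delta_i$ be controlled and let $m$ be a stable level. Then every cluster $Y$ with non-elementary stabilizer lies over $s(\beta(Y))$.
\end{Lemma}

\noindent{\em Proof } Put $\beta=\beta(Y)$ and suppose that $Y$ lies over $s\neq s(\beta)$. We have $G_Y\le G_s\cap G_\beta$.

We first show that $G_Y$ is a non-trivial free product. If $i=0$ then $s\notin\Omega$, as a non-elementary group fixes at most one branch. So $G_Y$ acts on the component $s$ of the forest $\Gamma$, with trivial edge stabilizers and without a fixed vertex. If $i\ge1$ then $G_Y$ acts on the tree $s\subset I(S_{i-1})$. This action is free. Indeed, if $1\neq g\in G_\beta$ fixed a vertex of $s$ then $M_g$ would lie in $s$ and be adjacent to the image of $\beta$, so that $s=s(\beta)$. As $G_Y$ is not cyclic we get $G_Y=K_1*K_2$ with $K_1,K_2\neq1$ in both cases.

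Let $G_Y$ act affinely on $\U$ such that $K_1$ fixes $0$ and $K_2$ fixes $1$. This action has no fixed point. Every elementary subgroup of $G_Y$ is cyclic or conjugate into a factor, and so has a fixed point. Choose a function $f_Y$ on $Y^*$ that is equivariant for this action. Define $\alpha$ to be $\delta f_Y$ on the sides of $Y$, extend it equivariantly to the translates of $Y$, and let it be zero elsewhere. A cluster that contains a flap lies over the image of its own branch, so it is not a translate of $Y$. Hence $\alpha$ is flat.

As $X_m$ is independent, Lemma~\ref{flat} gives $\alpha=\delta F$ with $F$ equivariant for an admissible action. On $Y^*$ the functions $F$ and $f_Y$ differ by a constant. So the two affine actions of $G_Y$ are conjugate by a translation. But $G_Y\le G_\beta$ has a fixed point in the admissible action, a contradiction.\hfill$\Box$

\medskip We come to the main step.

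\begin{Lemma}\label{forest} For every $i$ the graph $I(S_i)$ is a forest.
\end{Lemma}

\noindent{\em Proof } We argue by induction on $i$. Let $X_0\subset\Delta_i$ be controlled and let $m$ be a stable level. For a chain $z$ in $X_n$ let $\nu_z(s,M)$ be the sum of the coefficients of $\partial z$ at the vertices that lie over $s\in S_i$ and have label $M$. We prove the following by downward induction on $n\le m$.

\medskip\noindent $(*)$\quad If $z$ is a balanced chain in $X_n$ that lies over a single point $v\in V_n$, then $\nu_z(s,M)=0$ for all $s$ and $M$.

\medskip The case $n=0$ implies the lemma. Indeed, let $M_0,s_1,M_1,\ldots,s_k,M_k=M_0$ be an embedded cycle in $I(S_i)$, and let $z$ be the sum of the edges from $(s_j,M_{j-1})$ to $(s_j,M_j)$. By Lemma~\ref{control} these edges lie in a controlled complex. The chain $z$ is balanced and $\nu_z(s_1,M_1)=1$, which contradicts $(*)$.

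\smallskip\noindent{\bf The case $n=m$.} Write $\partial z=\sum n_xx$. For each vertex $x$ met by $z$ choose an edge $e_x$ at $x$. For each $x$ with $n_x\neq0$ choose $1\neq g_x\in G_x$ and a path $\gamma_x$ from $e_x$ to $g_xe_x$ in the link of $x$. After passing to powers we can assume that any two of the $g_x$ are equal or generate subgroups with trivial intersection. Replace each edge $e=[x,y]$ of $z$ by a path from $e_x$ to $e$ in the link of $x$ followed by a path from $e$ to $e_y$ in the link of $y$. This gives a chain $\gamma_0$ with $\partial\gamma_0=\sum n_xe_x$. We regard all these chains as chains in $B$.

Let $\alpha$ be an equivariant function on the edges of $B$. The function $u$ of Lemma~\ref{flat} satisfies $(g_x-1)u(e_x,x)=\alpha(\gamma_x)$. As $c_\alpha$ is global and $z$ is balanced we get
$$0=c_\alpha(z)=\alpha(\gamma_0)-\sum_xn_xu(e_x,x)=\alpha(\gamma_0)+\sum_xn_x(1-g_x)^{-1}\alpha(\gamma_x).$$
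By Lemma~\ref{poles} there is, for each $g$ among the $g_x$, a finite chain $\eta_g$ such that
$$\sum_{g_x=g}n_x\gamma_x=(1-g)\eta_g,\qquad\hbox{and}\qquad\gamma_0+\sum_g\eta_g=0 .$$
Put $\theta_g=\partial\eta_g+\sum_{g_x=g}n_xe_x$. These two identities give $(1-g)\theta_g=0$ and $\sum_g\theta_g=0$. Since $\theta_g$ is finitely supported and $g$-invariant, it is supported on clusters that are fixed by a power of $g$.

Let $\theta(Y,M)$ be the coefficient of the cluster $Y$ in $\sum_{g\in M}\theta_g$. The coefficients of $\partial\eta_g$ add up to zero on each component of $B$. We therefore have
$$\sum_{Y\ {\rm over}\ s}\theta(Y,M)=\nu_z(s,M),\qquad\sum_M\theta(Y,M)=0,\qquad\sum_Y\theta(Y,M)=0,$$
where the last equation holds because $z$ is balanced.

If $\theta(Y,M)\neq0$ then $M\in\M(G_Y)$, and the second equation shows that $G_Y$ is non-elementary. So we can form the $1$-chain $\sum\theta(Y,M)\,[\beta(Y),M]$ in $I(\Omega)$. It is a cycle by the second and third equations, hence it is zero by Lemma~\ref{omega}. This means that $\sum_{\beta(Y)=\beta}\theta(Y,M)=0$ for all $\beta\in\Omega$ and all $M$. By Lemma~\ref{cluster} the clusters that contribute to $\nu_z(s,M)$ are precisely those with $s(\beta(Y))=s$. Hence $\nu_z(s,M)=0$.

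\smallskip\noindent{\bf The case $n<m$.} Direct the edges of $T_v$ from main to auxiliary vertices. For a track $\tau$ let $z\cdot\tau$ be the algebraic number of crossings of $z$ that belong to $\tau$. We claim that $z\cdot\tau=0$ for every free track $\tau$.

For each label of an ideal vertex met by $z$ choose an element $g_j$ that fixes all such vertices with this label and translates towards their common end. This is possible since their stabilizers are non-trivial subgroups of one cyclic group. The $g_j$ lie in distinct members of $\M$. By periodicity there are finite combinations $\gamma_0,\gamma_j$ of free tracks such that, as formal sums,
$$\sum_{\tau\ {\rm free}}(z\cdot\tau)\,\tau=\gamma_0+\sum_j\sum_{l\ge0}g_j^l\gamma_j .$$
Let $f$ be an equivariant function on the tracks. The cocycle $r(\delta f)$ on $X_n$ is global, so
$$0=r(\delta f)(z)=f(\gamma_0)+\sum_j(1-g_j)^{-1}f(\gamma_j).$$
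By Lemma~\ref{poles} we have $\gamma_j=(1-g_j)\eta_j$ and $\gamma_0+\sum\eta_j=0$. So the formal sum telescopes to zero, which proves the claim.

For a main vertex $w$ of $T_v$ let $z_w$ be the chain in $X_{n+1}$ formed by the passages of $z$ through $w$. Its boundary is $\sum(z\cdot\tau)\,\tau$, summed over the tracks that lie over edges at $w$. By the claim it is supported on labelled vertices. The labelled tracks over $w$ with a given label are exactly the labelled tracks over a single edge $\varepsilon$ at $w$. The algebraic number of crossings of $z$ with $\varepsilon$ is zero, because $z$ is balanced and $\phi(x)$ depends only on the label of a labelled vertex $x$. Thus $z_w$ is balanced, and $(*)$ applies to it.

It follows that for each $s$ the part of $z$ over $s$ crosses every edge of $T_v$ algebraically zero times. In other words the weights $\nu_z(s,M)$, placed at the points $\phi(M)\in T_v\cup\partial T_v$, add up to zero on each side of each edge. Only finitely many of them are non-zero and $\phi$ is injective. So they all vanish.\hfill$\Box$

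\medskip\noindent{\em Proof of Theorem~\ref{main}} We build a tower of height $q+1$ that starts with the point $S_q$. At a point $s\in S_{i+1}$ we use the component $s$ of $I(S_i)$. It is a tree by Lemma~\ref{forest}, its edge stabilizers are elementary, and its vertices lie in $S_i\sqcup\M$. At a point $s\in\pi_0(\Gamma)$ we use the component $s$ of $\Gamma$, which is a tree by Lemma~\ref{independent}. At members of $\M$ and at points of $\Omega$ we use a single point. The terminal groups are members of $\M$ or groups $G_\beta$ with $\beta\in\Omega$. The theorem now follows from Lemma~\ref{reduction}.\hfill$\Box$

\medskip\noindent{\em Proof of Corollary~\ref{cor}} Consider the tower given by Lemma~\ref{reduction} and let $h$ be its height. Its non-elementary terminal groups are the conjugates of the non-elementary terminal groups of the finite hierarchy.

1) A non-elementary unsplittable subgroup fixes exactly one point of each level, and so lies in exactly one terminal group of the tower.

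2) If $G_j$ fixes a point of the $n$-th level, $n<h$, and $G_{j+1}$ is elliptic in all elementary splittings of $G_j$, then $G_{j+1}$ fixes a point of the next level. So after $h$ such indices we reach a group $G_j$ that lies in an unsplittable group $A$. If $A\le G_i$ with $i<j$ then $A$ fixes a vertex in the splitting of $G_i$. This vertex is the only one fixed by $G_j$, so $A\le G_{i+1}$. Hence $G_j=A$, and the chain ends with $G_j$.

3) All edge groups of the finite hierarchy are finitely generated, and therefore so are all of its groups. If the terminal groups were finitely presented then $G$ would be finitely presented too.\hfill$\Box$

\end{document}
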